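\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Cyclic $2$-class groups in one-parameter families]{Cyclic $2$-class groups in one-parameter families of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any integer $k\ge1$, we show that there are infinitely many primes $p$ for which the $2$-class group of $\Q(\sqrt{-p})$ is cyclic of order $2^k$. The same holds for $\Q(\sqrt{-2p})$, and for $\Q(\sqrt{-qp})$ with any fixed prime $q\equiv3\pmod 4$. We also show that the exponent of the $2$-class group is unbounded in every family of complex quadratic fields whose discriminant has one varying prime factor. The primes are found by parity arguments with ternary quadratic forms and Hurwitz class numbers.
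\end{abstract}

\maketitle

\section{Introduction}

By genus theory, a complex quadratic field has a non-trivial cyclic $2$-class group precisely when its discriminant is a product of two prime discriminants. Dominguez, Miller and Wong \cite{DMW} proved that each group $\Z/2^k$ arises from infinitely many such fields, and Lopez \cite{Lop} adapted their argument to $\Z/2\times\Z/2^k$. Both papers use the circle method, which needs two prime factors of the discriminant to vary at once.

Much less is known when only one prime varies. Write $C(D)$ for the $2$-class group of the complex quadratic field of discriminant $D$, and put $p^*=(-1)^{(p-1)/2}p$. Cohn and Lagarias \cite{CL} made conjectures on the distribution of $C(dp^*)$ for fixed $d$. For example, the class number of $\Q(\sqrt{-p})$ is expected to be divisible by $2^k$ for a set of primes of density $2^{-k}$. Elements of order at most $8$ are governed by Chebotarev conditions \cite{Ste}. Milovic \cite{Mil1} used primes of the form $a^2+c^4$ to show that $C(-4p)$ has an element of order $16$ infinitely often. Density theorems for order $16$ were obtained by Milovic \cite{Mil2} for $d=8$, by Koymans and Milovic \cite{KM} for $d=-8$, by Koymans \cite{Koy} for $d=-4$, and by Piccolo \cite{Pic} for a few odd $d$. Smith's theorem \cite{Smi} treats all powers of $2$, but it averages over all discriminants and gives no information on these thin families. To our knowledge, there is no $d$ for which $C(dp^*)$ was known to contain an element of order $32$ for infinitely many $p$.

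We show that in the theorem of \cite{DMW} the negative prime discriminant can be prescribed arbitrarily.

\begin{thm}\label{thm:main}
Let $d=-4$, $d=-8$, or $d=-q$ with $q\equiv3\pmod4$ prime. For any integer $k\ge1$, there exist infinitely many primes $p\equiv1\pmod 4$ for which $C(dp)$ is cyclic of order $2^k$.
\end{thm}

For $k\ge2$ this is a special case of the next theorem, which also contains the result of \cite{Lop}. A $2$-group is called elementary if it is killed by $2$.

\begin{thm}\label{thm:noncyclic}
Let $d<0$ be a fundamental discriminant with $C(d)$ elementary. For any integer $k\ge2$, there exist infinitely many primes $p\equiv1\pmod8$ such that
\[
C(dp)\ \cong\ C(d)\times\Z/2^k .
\]
In particular, for all $r\ge0$ and $k\ge1$, the group $(\Z/2)^r\times\Z/2^k$ is the $2$-class group of infinitely many complex quadratic fields.
\end{thm}

If we ask only for an element of large order, no hypothesis on $d$ is needed.

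\begin{thm}\label{thm:all}
Let $d\ne1$ be any fundamental discriminant. For any integer $k\ge1$, there exist infinitely many odd primes $p\nmid d$ such that $dp^*<0$ and $C(dp^*)$ contains an element of order $2^k$.
\end{thm}

As in \cite{DMW}, we produce an ideal class of large order from a norm equation, and use a genus character to see that the class is not a square. For $\Q(\sqrt{-p})$ the equation is $2\ell^{2^{k-1}}=x^2+py^2$. Finding primes among the values $2\ell^{2^{k-1}}-x^2$ is out of reach of sieve methods, but a prime times a square is enough here, and such values can be found by a parity count. Counts of this kind go back to Bouniakowsky and Liouville (see \cite{Dic}). For $d=-4$ the count comes from sums of three squares. For other $d<0$ we construct primes $\ell$ at which a genus of ternary forms behaves, modulo $16$, as if it had one class. For $d>0$ we show that a term in a class number relation of Hirzebruch--Zagier type is not periodic modulo $4$. The class group arguments are in \S\ref{sec:class}. Negative $d$ are treated in \S\ref{sec:ternary} and positive $d$ in \S\ref{sec:hurwitz}.

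\begin{remark}
These are existence theorems, and the conjectured densities remain open. For $d>0$ we do not determine the exact order of $C(dp^*)$. Our method imposes a single relation on the class group, so it does not realize all finite abelian $2$-groups, and it does not apply to class groups of real quadratic fields.
\end{remark}

\section{Prescribed $2$-class groups}\label{sec:class}

The first lemma is a variant of a classical argument, cf.\ \cite{AC} and \cite[Lemma 2.1]{DMW}. Using an ambiguous ideal removes the need for size conditions.

\begin{lem}\label{lem:order}
Let $D<-4$ be a fundamental discriminant and $K=\Q(\sqrt D)$. Let $c>1$ be a squarefree divisor of $D$ with $K\ne\Q(\sqrt{-c})$, let $\ell\nmid c$ be an odd prime, and let $m\ge1$ with $2^j\,\|\,m$. Suppose that some $\gamma\in\oo_K$ has norm $c\ell^m$ and trace prime to $\ell$. Then $\ell$ splits in $K$, and the order of the class of a prime above $\ell$ is exactly divisible by $2^{j+1}$.
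\end{lem}

\begin{proof}
Some prime $\fl$ above $\ell$ divides $\gamma$. It does not divide $\gamma+\bar\gamma$, so it does not divide $\bar\gamma$. Hence $\ell$ splits and $(\gamma)=\fc\,\fl^m$, where $\fc^2=(c)$. The units of $K$ are $\pm1$, so a generator of $\fc$ would be a square root of $\pm c$, and $K$ contains neither. Thus the class of $\fl^m$ has order $2$. The order of the class of $\fl$ therefore divides $2m$ but not $m$.
\end{proof}

We recall the facts from genus theory that we need. Let $D=D_1\cdots D_n<0$ be a product of prime discriminants, and let $\fq_i$ be the ramified prime above the prime $q_i\mid D_i$. Then $C(D)$ has rank $n-1$, and the $\fq_i$ generate its $2$-torsion. The genus character $\chi_{D_i}$ takes the value $\leg{D_i}{q_j}$ at $\fq_j$ for $j\ne i$, and the value $\leg{D/D_i}{q_i}$ at $\fq_i$ (Kronecker symbols). Let $R_D$ be the matrix of these values, written additively over $\Z/2$. By R\'edei's theorem \cite{Red}, the $4$-rank of $C(D)$ is $n-1-\operatorname{rank}R_D$.

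\begin{lem}\label{lem:exact}
Let $d<0$ be a fundamental discriminant with $C(d)$ elementary. Let $p\equiv1\pmod8$ be a prime with $\leg pq=1$ for every odd prime $q\mid d$. Let $\fl$ be a split prime of $\Q(\sqrt{dp})$ whose norm $\ell$ is odd and satisfies $\leg d\ell=-1$. If the order of the class of $\fl$ is exactly divisible by $2^k$, then $C(dp)\cong C(d)\times\Z/2^k$.
\end{lem}

\begin{proof}
Write $d=d_1\cdots d_t$ as a product of prime discriminants. By quadratic reciprocity $\leg{d_i}p=\leg p{q_i}=1$ for all $i$. So $R_{dp}$ is obtained from $R_d$ by adding a zero row and a zero column. Hence $C=C(dp)$ has rank $t$ and $4$-rank $1$, that is,
\[
C\ \cong\ (\Z/2)^{t-1}\times\Z/2^{k'}\ \cong\ C(d)\times\Z/2^{k'}
\]
for some $k'\ge2$. The genus character $\chi_p=\chi_d$ is trivial on all ramified primes, so it is trivial on $C[2]+2C$. This subgroup consists of the elements of order less than $2^{k'}$. Since $\chi_d(\fl)=-1$, the image of $\fl$ in $C$ has order $2^{k'}$, and $k'=k$.
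\end{proof}

\begin{cor}\label{cor:criterion}
Let $d<0$ be a fundamental discriminant and write $\Q(\sqrt d)=\Q(\sqrt{-\delta})$ with $\delta\ge1$ squarefree. Put $c=\delta$ if $\delta>1$, and $c=2$ if $\delta=1$. Let $p\equiv1\pmod8$ be a prime with $\leg pq=1$ for every odd prime $q\mid d$, and let $\ell$ be an odd prime with $\leg d\ell=-1$. Suppose that $k\ge2$ and
\[
X^2+\delta pY^2\ =\ c\,\ell^{2^{k-1}},\qquad X,Y\in\Z,\quad \ell\nmid X.
\]
Then $C(dp)$ has an element of order $2^k$. If $C(d)$ is elementary, then $C(dp)\cong C(d)\times\Z/2^k$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:order} to $\gamma=X+Y\sqrt{-\delta p}$, and then Lemma \ref{lem:exact}.
\end{proof}

\section{Ternary forms}\label{sec:ternary}

In view of Corollary \ref{cor:criterion}, our results for negative $d$ reduce to the following Diophantine statement.

\begin{thm}\label{thm:dioph}\leavevmode
\begin{enumerate}
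\item[(a)] Let $\ell\equiv3\pmod8$ be prime. For every $a\ge1$ there exist a prime $p\equiv1\pmod8$ and integers $x,y$ with
\[
2\ell^{2a}=x^2+py^2,\qquad \ell\nmid x .
\]
\item[(b)] Let $\delta>1$ be squarefree and let $M$ be a positive multiple of $4\delta$. There is a prime $\ell\nmid M$ with $\leg{-\delta}\ell=-1$ such that for every $a\ge1$ there exist a prime $p$ and integers $x,y$ with
\[
\ell^{2a}=\delta M^2x^2+py^2,\qquad \ell\nmid x .
\]
\end{enumerate}
\end{thm}

We prove (a) in \S\ref{sec:three}. Part (b) needs an input from automorphic forms, given in \S\ref{sec:auto}, and is proved in \S\ref{sec:partb}. We deduce the main theorems in \S\ref{sec:deduce}.

\subsection{Preliminaries}

For a complex quadratic field $E$ of discriminant $\Delta$, put $\rho_E(n)=\sum_{m\mid n}\leg\Delta m$.

\begin{lem}\label{lem:parity}
Let $n_1,\dots,n_t$ be positive integers prime to $\Delta$, none of them a square. If $\sum_i\rho_E(n_i)\equiv2\pmod4$, then some $n_i$ is a prime times a square.
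\end{lem}

\begin{proof}
The function $\rho_E$ is multiplicative, and $\rho_E(p^j)$ is even when $p\nmid\Delta$ and $j$ is odd. So $4\mid\rho_E(n_i)$ as soon as two primes divide $n_i$ to odd powers.
\end{proof}

Let $(L,Q)$ be a positive definite ternary lattice with integral Gram matrix, and let $\X$ be the finite set of classes in its genus. For $L'\in\X$, let $r_n(L')$ be the number of $v\in L'$ with $Q(v)=n$. For a prime $\ell\nmid2\det L$, the lattice $L'$ has $\ell+1$ Kneser neighbors, one for each isotropic line in $L'/\ell L'$. Summing over the neighbors defines an operator $T_\ell$ on functions on $\X$. Eichler's commutation relation \cite{Eic} states that
\begin{equation}\label{eq:eichler}
T_\ell\, r_n\ =\ r_{\ell^2n}+\leg{-n\det L}{\ell}r_n+\ell\, r_{n/\ell^2},
\end{equation}
where the last term is $0$ unless $\ell^2\mid n$. Indeed, a vector of norm $n$ lies in one neighbor of $L'$ if it is in $\ell^{-1}L'\setminus L'$, in $1+\leg{-n\det L}\ell$ neighbors if it is in $L'\setminus\ell L'$, and in all of them if it is in $\ell L'$.

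Call $\ell\nmid2\det L$ \emph{good} for $L$ if $T_\ell f\equiv(\ell+1)f\pmod{16}$ for every $f:\X\to\Z$. If $\X$ has one element, then every such $\ell$ is good.

\begin{lem}\label{lem:count}
Let $\ell$ be good for $L$, and suppose that $\leg{-n\det L}\ell=1$. For $a\ge1$ and $L'\in\X$,
\[
\#\{v\in L'\setminus\ell L':\ Q(v)=n\ell^{2a}\}\ \equiv\ (\ell-1)\ell^{a-1}r_n(L')\pmod{16}.
\]
\end{lem}

\begin{proof}
Put $f_a=r_{n\ell^{2a}}$. By \eqref{eq:eichler}, $f_1=T_\ell f_0-f_0$ and $f_{a+1}=T_\ell f_a-\ell f_{a-1}$ for $a\ge1$. By induction $f_a\equiv\ell^af_0\pmod{16}$. The number to be computed is $f_a(L')-f_{a-1}(L')$.
\end{proof}

\subsection{Sums of Three Squares}\label{sec:three}

\begin{proof}[Proof of Theorem \ref{thm:dioph}(a)]
The form $x^2+u^2+v^2$ is alone in its genus and represents $2$ in $12$ ways. Since $\leg{-2}\ell=1$, Lemma \ref{lem:count} shows that the number $R$ of solutions of
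\[
x^2+u^2+v^2=2\ell^{2a},\qquad \ell\nmid\gcd(x,u,v),
\]
satisfies $R\equiv12(\ell-1)\ell^{a-1}\pmod{16}$.

As $\ell\equiv3\pmod4$, the condition $\ell\nmid\gcd(x,u,v)$ is equivalent to $\ell\nmid x$. Each solution has exactly two odd coordinates, so by symmetry $x$ is odd in $2R/3$ of them. Let $E=\Q(i)$. A positive integer $n$ has $4\rho_E(n)$ representations as $u^2+v^2$. Hence $2R/3=8S$, where
\[
S\ =\ \sum_{\substack{0<x<\sqrt2\,\ell^a\\ (x,2\ell)=1}}\rho_E(2\ell^{2a}-x^2).
\]
Therefore $S\equiv(\ell-1)\ell^{a-1}\equiv2\pmod4$. Each number $2\ell^{2a}-x^2$ in this sum is $1$ modulo $8$, and is a quadratic non-residue modulo $\ell$. By Lemma \ref{lem:parity} one of them equals $py^2$, and then $p\equiv1\pmod8$.
\end{proof}

For example, if $\ell=3$ and $a=2$, the numbers in the sum are $161$, $137$, $113$ and $41$, and $S=0+2+2+2$. For each of the three primes, $C(-4p)$ has order $8$.

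\subsection{Automorphic Input}\label{sec:auto}

The genera needed for (b) have many classes, so we must construct good primes. Following Serre \cite{Ser}, we control Hecke operators by the Chebotarev theorem. Taking Frobenius close to the identity would give good primes $\ell\equiv1\pmod 8$, for which the count in Lemma \ref{lem:count} is too divisible by $2$. Instead we use the decomposition group of a prime at which $L$ is anisotropic.

\begin{lem}\label{lem:good}
Let $s$ be an odd prime. Suppose that over $\Z_s$ the form $Q$ is equivalent to $e_1x^2+e_2u^2+se_3v^2$, where the $e_i$ are units and $\leg{-e_1e_2}s=-1$. Let $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ lie in a decomposition group at $s$, and let $F_0/\Q$ be a finite Galois extension. Then infinitely many primes $\ell$ are good for $L$ and have Frobenius conjugate to $\sigma$ on $F_0$.
\end{lem}

\begin{proof}
Put $V=L\otimes\Q$. Its even Clifford algebra $B$ is a definite quaternion algebra, and $SO(V)\cong B^\times/\Q^\times$. This identifies $\X$ with
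\[
B^\times\backslash\widehat B^\times/U,
\]
where $\widehat B$ denotes the finite adeles of $B$ and $U$ is the stabilizer of $\widehat L$, which contains the center. It also identifies $T_\ell$ with the usual Hecke operator (see for instance \cite{HTV}). The valuation of $e_1x^2+e_2u^2$ is twice the smaller of the valuations of $x$ and $u$. It follows that $V_s$ is anisotropic and that $L_s=\{w\in V_s:Q(w)\in\Z_s\}$. Thus $B$ is ramified at $s$, and $U$ contains all of $B_s^\times$.

The $T_\ell$ are commuting integer matrices, self-adjoint for a positive definite inner product. Fix a common eigenbasis over $\overline\Q$ and an embedding $\overline\Q\subset\overline\Q_2$. Each system of eigenvalues $(a_\ell)$ comes from an automorphic representation $\pi$ of $B^\times$ which is trivial on the center, on $B_\infty^\times$ and on $B_s^\times$. Let $\omega$ be the $2$-adic cyclotomic character. We attach to $\pi$ a two-dimensional $2$-adic Galois representation $\varrho$ as follows.
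\begin{itemize}
\item If $\pi$ is one-dimensional, then $\pi=\xi\circ\operatorname{Nrd}$, where $\xi^2=1$ and $\xi$ is trivial on $\Q_s^\times$. Then $a_\ell=\xi(\ell)(1+\ell)$, and we take $\varrho=\xi\oplus\xi\omega$.
\item Otherwise, by the Jacquet--Langlands correspondence \cite{JL}, the $a_\ell$ are the eigenvalues of a newform of weight $2$ and trivial character whose local component at $s$ is the untwisted Steinberg representation. We take $\varrho$ to be its Galois representation. By local--global compatibility \cite{Car}, the restriction of $\varrho$ to a decomposition group at $s$ has semisimplification $1\oplus\omega$.
\end{itemize}
In both cases $\tr\varrho(\operatorname{Frob}_\ell)=a_\ell$ for $\ell\nmid 2\det L$, and $\tr\varrho(\sigma)=1+\omega(\sigma)$.

Only finitely many $\varrho$ occur, and each has finite image modulo $2^N$. For any $N$, the Chebotarev theorem gives infinitely many $\ell$ whose Frobenius is conjugate to $\sigma$ on the compositum of $F_0$ and the fields cut out by $\omega$ and by all the $\varrho$ modulo $2^N$. For these $\ell$, every eigenvalue of $T_\ell-(\ell+1)$ is divisible by $2^N$. The eigenbasis does not depend on $\ell$. So if $N$ is large enough, every entry of the integer matrix $T_\ell-(\ell+1)$ is divisible by $16$.
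\end{proof}

\subsection{Proof of Theorem \ref{thm:dioph}(b)}\label{sec:partb}

Choose a prime $s\nmid M$ with
\[
s\equiv5\pmod8,\qquad \leg\delta s=-1.
\]
If $\delta=2$, the first condition implies the second. Otherwise $\sqrt\delta\notin\Q(\zeta_8)$, and the conditions are independent. Let $E=\Q(\sqrt{-s})$, of discriminant $-4s$. Let $g_1,\dots,g_t$ represent the proper classes in the principal genus of binary forms of this discriminant. A positive integer $n\equiv1\pmod4$ prime to $s$ is not represented by the other genus, so
\begin{equation}\label{eq:binary}
\sum_{i=1}^t\#\{(u,v)\in\Z^2:g_i(u,v)=n\}\ =\ 2\rho_E(n).
\end{equation}

The ternary forms $Q_i=\delta M^2x^2+g_i(u,v)$ all lie in the genus of $\delta M^2x^2+u^2+sv^2$, which has determinant $\delta M^2s$. Since $\leg{-\delta}s=-1$, Lemma \ref{lem:good} applies to this genus. Take for $\sigma$ a Frobenius element at $s$ with $\sigma\sqrt{-s}=-\sqrt{-s}$. This is possible because $s$ ramifies in $E$, so that we may adjust $\sigma$ by inertia. With $F_0=\Q(\zeta_8,\sqrt\delta,\sqrt{-s})$ we obtain a good prime $\ell\nmid Ms$ such that
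\[
\ell\equiv5\pmod8,\qquad\leg\delta\ell=-1,\qquad\leg{-s}\ell=-1 .
\]
In particular $\leg{-\delta}\ell=-1$ and $\leg{-\delta M^2s}\ell=1$.

Fix $a\ge1$. Let $R$ be the total number, over all $i$, of solutions of $Q_i(x,u,v)=\ell^{2a}$ with $\ell\nmid\gcd(x,u,v)$. A solution of $Q_i=1$ has $x=0$, so by \eqref{eq:binary} there are two of these in total. Lemma \ref{lem:count} with $n=1$ gives
\[
R\ \equiv\ 2(\ell-1)\ell^{a-1}\ \equiv\ 8\pmod{16}.
\]

Since $\ell$ is inert in $E$, the condition $\ell\nmid\gcd(x,u,v)$ is equivalent to $\ell\nmid x$. The number $n_x=\ell^{2a}-\delta M^2x^2$ is $1$ modulo $4$, and it is prime to $s$ because $\leg\delta s=-1$. Hence by \eqref{eq:binary},
\[
R\ =\ 4\sum_{\substack{x>0,\ \ell\nmid x\\ n_x>0}}\rho_E(n_x),
\]
and the sum is $2$ modulo $4$. None of these $n_x$ is a square, since $\leg{n_x}\ell=\leg{-\delta}\ell=-1$. By Lemma \ref{lem:parity}, one of them is a prime times a square. \qed

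\subsection{Proof of the Main Theorems for Negative $d$}\label{sec:deduce}

Let $d<0$ and $k\ge2$, and put $a=2^{k-2}$. We show that infinitely many primes $p$ satisfy the hypotheses of Corollary \ref{cor:criterion}. Let $P$ be any finite set of primes that are $1$ modulo $8$.

If $d=-4$, choose a prime $\ell\equiv3\pmod8$ which is $1$ modulo every prime in $P$, and apply Theorem \ref{thm:dioph}(a). The resulting prime $p$ satisfies the hypotheses. It has $\leg p\ell=\leg{-1}\ell=-1$, whereas the primes in $P$ are residues modulo $\ell$. So $p\notin P$.

If $d\ne-4$, then $\delta>1$. Apply Theorem \ref{thm:dioph}(b) with $M=4\delta\prod_{q\in P}q$. Then $py^2\equiv\ell^{2a}\pmod{M^2}$, so $p$ is prime to $M$ and is a square modulo $M^2$. Thus $p\notin P$, $p\equiv1\pmod8$, and $\leg pq=1$ for all odd primes $q\mid d$. The equation in the corollary holds with $X=\delta Mx$ and $Y=y$.

This proves the first assertion of Theorem \ref{thm:noncyclic}, Theorem \ref{thm:main} for $k\ge2$, and Theorem \ref{thm:all} for $d<0$.

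For Theorem \ref{thm:main} with $k=1$, let $q$ be the prime dividing $d$, and take any $p\equiv1\pmod4$ with $\leg pq=-1$. Then $R_{dp}\ne0$, so $C(dp)\cong\Z/2$.

Finally, let $q_1,\dots,q_r\equiv5\pmod{12}$ be distinct primes that are quadratic residues of one another, and put $d=-3q_1\cdots q_r$. Then $R_d$ contains an $r\times r$ identity matrix, so $C(d)\cong(\Z/2)^r$. There are infinitely many such $d$ for each $r\ge1$. This gives the last assertion of Theorem \ref{thm:noncyclic}, including the case $k=1$. \qed

\section{Hurwitz class numbers}\label{sec:hurwitz}

It remains to prove Theorem \ref{thm:all} for $d>0$. Now $p\equiv3\pmod4$, and we detect such primes by the parity of the Hurwitz class number $H(n)$. As usual $H(0)=-1/12$, and $H(n)=0$ unless $n$ is a non-negative integer. Write $\Z_{(2)}$ for the ring of rational numbers with odd denominator.

\subsection{Preliminaries}

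\begin{lem}\label{lem:hparity}
If $n\equiv3\pmod4$ and $H(n)\notin2\Z_{(2)}$, then $n=py^2$ with $p\equiv3\pmod4$ prime.
\end{lem}

\begin{proof}
Write $-n=D_0y^2$ with $D_0<0$ an odd fundamental discriminant. Then $3H(n)$ is an integer multiple of the class number of $\Q(\sqrt{D_0})$. By genus theory this class number is even unless $-D_0$ is prime.
\end{proof}

The next lemma comes from the class number relation of Hirzebruch and Zagier \cite{HZ}, with a congruence condition inserted; cf.\ Mertens \cite{Mer}. The holomorphic projection of such products has been used to study congruences of Hurwitz class numbers in \cite{BRR}.

\begin{lem}\label{lem:HZ}
Let $A>0$ be an integer that is not a square, and let $\phi:\Z\to\{0,1\}$ be even and periodic. For $N\ge1$ put
\begin{align*}
B(N)&=\frac1{4\sqrt A}\sum_{\substack{x,y\in\Z\\x^2-Ay^2=N}}\phi(x)\bigl(|x|-\sqrt A\,|y|\bigr),\\
b(N)&=\sum_{x\in\Z}\phi(x)H\Bigl(\frac{N-x^2}A\Bigr)+B(N).
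\end{align*}
For any prime $\ell$ and any $N,h\ge1$, the sequence $j\mapsto b(N\ell^{hj})$ satisfies a linear recurrence whose characteristic polynomial is monic with integer coefficients.
\end{lem}

\begin{proof}
Write $q=e^{2\pi i\tau}$ and $v=\operatorname{Im}\tau$. By a theorem of Zagier \cite[Ch.~2]{HZ}, the function
\[
\mathcal F(\tau)=\sum_{n\ge0}H(n)q^n+\frac1{16\pi\sqrt v}\sum_{y\in\Z}\Bigl(\int_1^\infty t^{-3/2}e^{-4\pi y^2vt}\,dt\Bigr)q^{-y^2}
\]
transforms with weight $3/2$ under $\Gamma_0(4)$, and at each cusp it is a constant plus $O(v^{-1/2})$. Hence
\[
\Phi(\tau)=\mathcal F(A\tau)\sum_{x\in\Z}\phi(x)q^{x^2}=\sum_{N\in\Z}a(N,v)q^N
\]
transforms with weight $2$ under some $\Gamma_1(W)$ and behaves in the same way at the cusps. We may assume that $\ell\mid W$. For such a function, holomorphic projection (\cite[Ch.~IV, Prop.~6.2]{GZ}, \cite[Thm.~3.3]{IRR}, \cite[\S4]{Mer}) shows that the numbers
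\begin{equation}\label{eq:proj}
4\pi N\int_0^\infty a(N,v)e^{-4\pi Nv}\,dv\qquad(N\ge1),
\end{equation}
provided the integrals converge absolutely, are the Fourier coefficients of an element of $M_2(\Gamma_1(W))\oplus\C E_2$.

The holomorphic part of $\mathcal F$ contributes the first sum in $b(N)$ to \eqref{eq:proj}. A solution of $x^2-Ay^2=N$ contributes $\phi(x)$ times
\begin{align*}
\frac N{4\sqrt A}\int_1^\infty\!\!\int_0^\infty \frac{e^{-4\pi v(N+Ay^2t)}}{t^{3/2}v^{1/2}}\,dv\,dt
&=\frac N{8\sqrt A}\int_1^\infty\frac{dt}{t^{3/2}(N+Ay^2t)^{1/2}}\\
&=\frac{|x|-\sqrt A\,|y|}{4\sqrt A}.
\end{align*}
These terms are positive. Their sum converges, since by the theory of Pell's equation it consists of finitely many convergent geometric series. So \eqref{eq:proj} converges absolutely and equals $b(N)$.

The operator $U_\ell$ preserves the finite-dimensional space $M_2(\Gamma_1(W))\oplus\C E_2$, and its eigenvalues there are algebraic integers. Thus $U_\ell^h$ is annihilated on this space by a monic integer polynomial, which gives the recurrence.
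\end{proof}

\subsection{Contribution from the Real Quadratic Field}\label{sec:real}

Fix a fundamental discriminant $d>1$ and an integer $k\ge1$. Let $F=\Q(\sqrt d)\subset\mathbf R$, with conjugation $\lambda\mapsto\lambda'$, and let $\eta>1$ generate its group of totally positive units. Let $\alpha$ be $1+\eta$ divided by the largest rational integer that divides it in $\oo_F$. Then $\alpha$ is totally positive and $\alpha/\alpha'=\eta$. So $(\alpha)$ is a product of distinct ramified primes, and $c=\alpha\alpha'$ is a squarefree divisor of $d$. We have $c>1$, for otherwise $\eta=\alpha^2$ would be the square of a totally positive unit. Write
\[
\alpha=\tfrac12\bigl(x_0+y_0\sqrt d\bigr),\qquad A=dy_0^2=x_0^2-4c,\qquad M=4dA,
\]
where $x_0,y_0$ are positive integers.

Choose $g\ge1$ with $\eta^g\equiv1\pmod M$. Choose a prime $\ell$ that splits in $F$ and is prime to $M(\eta^g-1)$, and let $\fl$ be a prime above it. Choose a positive multiple $h$ of $2^k$ such that $\fl^h$ has a totally positive generator
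\begin{equation}\label{eq:varpi}
\varpi\equiv1\pmod{M(\eta^g-1)} .
\end{equation}
Then $\ell^h=\varpi\varpi'\equiv1\pmod M$. Let $\phi(x)=1$ if $\ell\nmid x$ and $x^2\equiv x_0^2\pmod M$, and let $\phi(x)=0$ otherwise. Put $N_j=4c\ell^{hj}$. If $x^2\equiv x_0^2\pmod M$ and $j\ge0$, then $N_j-x^2\equiv-A\pmod M$, so
\begin{equation}\label{eq:minusone}
\frac{N_j-x^2}A\ \text{ is an integer congruent to $-1$ modulo $4d$.}
\end{equation}

\begin{lem}\label{lem:aperiodic}
The numbers $B(N_j)$, $j\ge1$, are rational, and their images in $\Q/4\Z_{(2)}$ do not form an eventually periodic sequence.
\end{lem}

\begin{proof}
Let $I$ be the set of $i\in\Z$ with $\Tr(\alpha\eta^i)^2\equiv x_0^2\pmod M$. It contains $0$ and is periodic modulo $g$. Put $\lambda_{ij}=\alpha\eta^i\varpi^j$. For $i\in I$ and $j\ge0$, the square of the rational number
\[
\Tr(\lambda_{ij}/\sqrt A)=(\lambda_{ij}-\lambda_{ij}')/\sqrt A
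\]
is $(\Tr(\lambda_{ij})^2-N_j)/A$. By \eqref{eq:varpi} and \eqref{eq:minusone}, this rational number is therefore an odd integer.

Let $j\ge1$, and consider a solution of $x^2-Ay^2=N_j$ with $x>0$ and $\phi(x)=1$. Then $\lambda=\frac12(x+y\sqrt A)$ is a totally positive integer of $F$ with norm $c\ell^{hj}$ and trace prime to $\ell$. So exactly one of $\lambda,\lambda'$ generates $(\alpha)\fl^{hj}$, and it equals $\lambda_{ij}$ for some $i\in I$. Conversely, by the previous paragraph, each $\lambda_{ij}$ with $i\in I$ gives such a solution. Since $x-\sqrt A\,|y|=2\min(\lambda,\lambda')$, allowing for the signs of $x$ and $y$ we obtain
\begin{equation}\label{eq:min}
B(N_j)=\frac2{\sqrt A}\sum_{i\in I}\min(\lambda_{ij},\lambda_{ij}').
\end{equation}

We have $\lambda_{ij}/\lambda_{ij}'=\eta^{2i+1}(\varpi/\varpi')^j$. Thus $\lambda_{ij}>\lambda'_{ij}$ exactly when $i\ge J_j$, where $J_j$ is the least integer exceeding $-\frac12-j\vartheta$ and
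\[
\vartheta=\frac{\log(\varpi/\varpi')}{2\log\eta}.
\]
The number $\vartheta$ is irrational, because no non-trivial power of $\varpi/\varpi'$ is a unit.

For $J\in\Z$ put $S(J)=\sum_{i\in I,\,i<J}\alpha\eta^i$. The periodicity of $I$ gives
\begin{equation}\label{eq:S}
(\eta^g-1)S(J)=\sum_{i\in I,\ J\le i<J+g}\alpha\eta^i\ \in\ \oo_F .
\end{equation}
So $S(J)\in F$, and conjugating \eqref{eq:S} shows that $S(J)'=-\sum_{i\in I,\,i\ge J}\alpha'\eta^{-i}$. Hence \eqref{eq:min} becomes
\[
B(N_j)=2\Tr\bigl(\varpi^jS(J_j)/\sqrt A\bigr),
\]
which is rational. By \eqref{eq:varpi} and \eqref{eq:S}, the element $(\varpi^j-1)S(J)/\sqrt A$ lies in $4\oo_F$. Therefore
\[
B(N_j)\equiv2\beta(J_j)\pmod{4\Z},\qquad\text{where }\ \beta(J)=\Tr\bigl(S(J)/\sqrt A\bigr).
\]

The difference $\beta(J+1)-\beta(J)$ is the odd integer $\Tr(\lambda_{J0}/\sqrt A)$ if $J\in I$, and is $0$ otherwise. So $\beta$ has period $2g$ modulo $2\Z$, and $\beta(1)-\beta(0)$ is odd. As $j$ runs through any infinite arithmetic progression, $j\vartheta$ is dense modulo $2g$. Hence $J_j$ is congruent to each of $0$ and $1$ modulo $2g$ infinitely often. Thus $B(N_j)$ is not eventually constant modulo $4\Z_{(2)}$ on any progression.
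\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

The case $d<0$ was settled in \S\ref{sec:deduce}, so let $d>1$ and keep the notation of \S\ref{sec:real}. The numbers $b(N_j)$, $j\ge1$, are rational by Lemma \ref{lem:aperiodic}. By Lemma \ref{lem:HZ} they satisfy a monic recurrence over $\Z$. So they have bounded denominators and are eventually periodic modulo $4\Z_{(2)}$. By Lemma \ref{lem:aperiodic} this fails for $B(N_j)$. Hence there is a $j\ge1$ with
\[
b(N_j)-B(N_j)\ =\ 2\sum_{x>0}\phi(x)H\Bigl(\frac{N_j-x^2}A\Bigr)\ \notin\ 4\Z_{(2)} .
\]
By \eqref{eq:minusone} and Lemma \ref{lem:hparity}, there is an $x$ prime to $\ell$ such that $N_j-x^2=Apy^2$, where $p\equiv3\pmod4$ is prime and $p\nmid d$.

The number $\gamma=\frac12(x+y_0y\sqrt{-dp})$ has trace $x$ and norm $c\ell^{hj}$. It is therefore an integer of the field $K$ of discriminant $-dp=dp^*$. Since $p$ ramifies in $K$ and $p\nmid2c$, we have $K\ne\Q(\sqrt{-c})$. As $2^k\mid h$, Lemma \ref{lem:order} shows that $C(dp^*)$ has an element of order $2^k$.

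Since $k$ was arbitrary, the exponent of $C(dp^*)$ is unbounded in this family. So for each $k$ there are infinitely many such primes $p$. \qed

\begin{thebibliography}{99}

\bibitem{AC} N. C. Ankeny and S. Chowla, \emph{On the divisibility of the class number of quadratic fields}, Pacific J. Math. \textbf{5} (1955).

\bibitem{BRR} O. Beckwith, M. Raum and O. Richter, \emph{Nonholomorphic Ramanujan-type congruences for Hurwitz class numbers}, Proc. Natl. Acad. Sci. USA \textbf{117} (2020).

\bibitem{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem{CL} H. Cohn and J. C. Lagarias, \emph{On the existence of fields governing the $2$-invariants of the classgroup of $\Q(\sqrt{dp})$ as $p$ varies}, Math. Comp. \textbf{41} (1983).

\bibitem{Dic} L. E. Dickson, \emph{History of the theory of numbers}, vols. I and II, Carnegie Institution, 1919--1920.

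\bibitem{DMW} C. Dominguez, S. J. Miller and S. Wong, \emph{Quadratic fields with cyclic $2$-class groups}, J. Number Theory \textbf{133} (2013); arXiv:1211.2605.

\bibitem{Eic} M. Eichler, \emph{Quadratische Formen und orthogonale Gruppen}, Springer, 1952.

\bibitem{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).

\bibitem{HTV} J. Hein, G. Tornar\'ia and J. Voight, \emph{Computing Hilbert modular forms as orthogonal modular forms}, arXiv:2506.21981.

\bibitem{HZ} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. \textbf{36} (1976).

\bibitem{IRR} \"O. Imamo\u{g}lu, M. Raum and O. Richter, \emph{Holomorphic projections and Ramanujan's mock theta functions}, Proc. Natl. Acad. Sci. USA \textbf{111} (2014).

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

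\bibitem{Koy} P. Koymans, \emph{The $16$-rank of $\Q(\sqrt{-p})$}, Algebra Number Theory \textbf{14} (2020).

\bibitem{KM} P. Koymans and D. Milovic, \emph{On the $16$-rank of class groups of $\Q(\sqrt{-2p})$ for primes $p\equiv1\bmod4$}, Int. Math. Res. Not. (2019); arXiv:1705.05505.

\bibitem{Lop} A. Lopez, \emph{Imaginary quadratic fields with $2$-class group of type $(2,2^\ell)$}, Funct. Approx. Comment. Math. \textbf{52} (2015); arXiv:1302.3453.

\bibitem{Mer} M. H. Mertens, \emph{Eichler--Selberg type identities for mixed mock modular forms}, Adv. Math. \textbf{301} (2016); arXiv:1404.5491.

\bibitem{Mil1} D. Milovic, \emph{The infinitude of $\Q(\sqrt{-p})$ with class number divisible by $16$}, Acta Arith. \textbf{178} (2017).

\bibitem{Mil2} D. Milovic, \emph{On the $16$-rank of class groups of $\Q(\sqrt{-8p})$ for $p\equiv-1\bmod4$}, Geom. Funct. Anal. \textbf{27} (2017).

\bibitem{Pic} M. Piccolo, \emph{On the $16$-rank of class groups of $\Q(\sqrt{-3p})$ for primes $p$ congruent to $1$ modulo $4$}, Acta Arith. \textbf{202} (2022).

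\bibitem{Red} L. R\'edei, \emph{Arithmetischer Beweis des Satzes \"uber die Anzahl der durch vier teilbaren Invarianten der absoluten Klassengruppe im quadratischen Zahlk\"orper}, J. Reine Angew. Math. \textbf{171} (1934).

\bibitem{Ser} J.-P. Serre, \emph{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. \textbf{22} (1976).

\bibitem{Smi} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Ste} P. Stevenhagen, \emph{Ray class groups and governing fields}, Publ. Math. Fac. Sci. Besan\c{c}on, 1989.

\end{thebibliography}

\end{document}
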